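# The optimal exponent in stochastic homogenization of viscous Hamilton–Jacobi equations with convex Hamiltonian and degenerate diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that convex, possibly degenerate, viscous Hamilton–Jacobi equations in a random medium with a finite range of dependence homogenize at the rate $\varepsilon^{1/2}$, up to a logarithmic factor, away from the minimum of the effective Hamiltonian. The exponent is optimal in every dimension, and at the minimum no rate holds in general. Only convexity, growth and continuity are required of the Hamiltonian. For such equations there are no optimal paths to rearrange and no Hopf–Cole transform. We replace both by comparing many solutions under one probability measure, the optimal measure of a reference solution. Together with a concentration estimate and a renormalization argument, this gives the rate for affine data and carries it over to all Lipschitz data.

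**Key words:** stochastic homogenization, viscous Hamilton–Jacobi equation, degenerate diffusion, change of measure, rate of convergence.

**AMS subject classifications.** 35B27, 35F21, 60H30, 60K37.

## 1 Introduction

Viscous Hamilton–Jacobi equations with random coefficients govern the optimal control and the large deviations of a diffusion in a disordered medium. On large scales their solutions approach those of a deterministic first-order equation. The error has a random part and a systematic part. The sharp tools for the second part rely on optimal paths, which the noise destroys. This paper determines the optimal exponent of convergence for convex Hamiltonians.

Qualitative homogenization is due to Souganidis [21] and Rezakhanlou and Tarver [20] for first-order equations. Lions and Souganidis [17] and Kosygina, Rezakhanlou, and Varadhan [15] treated viscous equations; see also Armstrong and Tran [5].

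Algebraic rates under a finite range of dependence were obtained by Armstrong, Cardaliaguet, and Souganidis [4] in the first-order case. Armstrong and Cardaliaguet [2] obtained them in the viscous case, and theirs is the work closest to ours. Both papers impose structural conditions on the Hamiltonian. They bound the systematic error of the metric problem at distance $r$ by $r^{2/3}$, up to logarithms, and the resulting exponents do not exceed $1/3$. On the *flat spot*, where the effective Hamiltonian is minimal, convergence can be logarithmic [23] or arbitrarily slow [4].

The exponent $1/2$ is known in models with more structure. Kesten [14] and Alexander [1] reached it for first-passage percolation, Sznitman [22] for Brownian motion in a Poissonian potential, and Cooperman [7] for the G equation. In periodic media with nondegenerate viscosity, Qian, Sprekeler, Tran, and Yu [19] proved that $\varepsilon^{1/2}$ is optimal. Liu, Tran, and Yu [18] improved this for quadratic Hamiltonians by the Hopf–Cole transform.

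Our problem is the following. For a Lipschitz function $g$ and $A=\frac12\sigma\sigma^\top$, let $u^\varepsilon$ solve
$$
u^\varepsilon_t-\varepsilon\operatorname{tr}\big(A(x/\varepsilon)D^2u^\varepsilon\big)+H(x/\varepsilon,Du^\varepsilon)=0\ \text{ in }\mathbb R^n\times(0,\infty),\qquad u^\varepsilon(\cdot,0)=g. \tag{1.1}
$$
Its limit $u$ solves
$$
u_t+\bar H(Du)=0,\qquad u(\cdot,0)=g. \tag{1.2}
$$

**Problem (R).** Find the largest $\alpha$ such that, in every medium satisfying Assumption 1 below, $|u^\varepsilon-u|\le\varepsilon^{\alpha-o(1)}$ with high probability at the points where $\bar H(Du)>\min\bar H$.

The main obstacle is that the solution operator of (1.1) does not commute with minima. For first-order equations, that property is what allows a solution to be decomposed into simple pieces.

We get around it with an idea from the maximum principle of Hu, Li, and Wen [12], which builds on Delbaen, Hu, and Richou [11]. They estimate every perturbation of a backward stochastic differential equation (BSDE) under one fixed measure attached to the reference solution. Under that measure the linear part of the generator disappears, and convexity gives the remainder a sign. We apply this to many solutions at once. It shows that the solution operator commutes with a minimum of $J$ data up to an error $\sqrt{t\log J}$.

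The proof then has four parts. First, under the sign condition $H(\cdot,0)\le0$, we prove concentration for the metric problem. Second, we deduce the rate for affine data. Third, we pass to Lipschitz data with no loss, using the estimate for minima and John's ellipsoid. Finally, we remove the sign condition by constructing subsolutions that depend locally on the medium.

The paper makes three contributions.

- The answer to Problem (R) is $\alpha=1/2$ (Theorem 8.1 and Remark 8.3).
- No structural condition is needed, so random drifts are allowed. To our knowledge, no algebraic rate was available in this generality.
- If $H(\cdot,0)\le0=\min\bar H$, we obtain constants independent of the law and a one-sided rate on the flat spot (Corollary 8.2).

Section 2 contains the assumptions and known facts. Section 3 proves the estimate for minima. Sections 4–7 carry out the four parts above, and Section 8 states and proves the main results.

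## 2 Preliminaries

We write $B_\rho(x)$ for open balls, $B_\rho=B_\rho(0)$, $\langle y\rangle=\sqrt{1+|y|^2}$ and $\pi_p(y)=p\cdot y$. Matrices carry the Frobenius norm. Set
$$
F[w]:=-\operatorname{tr}(A(y)D^2w)+H(y,Dw).
$$
Differential inequalities are meant in the viscosity sense.

**Assumption 1.** There are constants $\gamma>1$ and $\Lambda,\ell\ge1$ such that the following hold.

(i) $|\sigma(y)|\le\Lambda$ and $|\sigma(y)-\sigma(y')|\le\Lambda|y-y'|$.

(ii) $H(y,\cdot)$ is convex, and
$$
\Lambda^{-1}|p|^\gamma-\Lambda\le H(y,p)\le\Lambda(1+|p|^\gamma),\qquad |H(y,p)-H(y',p)|\le\Lambda(1+|p|^\gamma)|y-y'|.
$$

(iii) The law $\mathbb P$ of $(\sigma,H)$ is invariant under translations of $\mathbb R^n$. If $\mathscr F(V)$ denotes the $\sigma$-field generated by the coefficients at points of $V$, then $\mathscr F(V)$ and $\mathscr F(V')$ are independent whenever $\operatorname{dist}(V,V')\ge\ell$.

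By convexity, $H$ is locally Lipschitz in $p$, uniformly in $y$. Until Section 7, constants $c,C$ depend only on $n,\gamma,\Lambda$ and the Lipschitz bound $L$ or $R$ under consideration.

We recall two known results. Part (i) can be found in [6, 9, 10], and part (ii) in [5, 17].

**Lemma 2.1.** *Let Assumption 1 hold.*

*(i) For uniformly continuous $g$, the problem*
$$
U_t+F[U]=0,\qquad U(\cdot,0)=g, \tag{2.1}
$$
*has a unique uniformly continuous solution $S_tg$. The semigroup $S_t$ preserves order and commutes with adding constants. If $|Dg|,|D^2g|\le L$, the solution is $C$-Lipschitz in space and time. Lipschitz sub- and supersolutions satisfy the comparison principle on bounded cylinders.*

*(ii) There is a deterministic convex $\bar H$, with the same upper and lower bounds as $H$, such that almost surely $u^\varepsilon\to u$ locally uniformly for every Lipschitz $g$.*

Note that $u^\varepsilon(x,t)=\varepsilon S_{t/\varepsilon}[\varepsilon^{-1}g(\varepsilon\,\cdot)](x/\varepsilon)$. Let $\varrho_\tau$ be an even mollifier supported in $B_\tau$, and put $\tilde g=g*\varrho_1$. There is $K(L)\ge L\vee1$ such that, for $L$-Lipschitz $g$,
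$$
|S_t\tilde g-S_tg|\le L,\qquad S_t\tilde g\ \text{ is $K(L)$-Lipschitz in space and time.} \tag{2.2}
$$

**Lemma 2.2.** *For $L\ge1$ there is $c_L$ with the following properties. Fix $(x,s)$ and set*
$$
\psi(y,r):=\log\big(1+\exp\{\langle y-x\rangle-1-c_L(s-r)\}\big).
$$

*(i) If $v$ is an $L$-Lipschitz subsolution of (2.1), then $v-\psi$ is a subsolution.*

*(ii) Let $v$ and $w$ be an $L$-Lipschitz subsolution and supersolution in $B_\rho(x)\times(0,s]$, where $\rho\ge1+(c_L+2L)s$. Then*
$$
(v-w)(x,s)\le1+\max_{\bar B_\rho(x)}(v-w)(\cdot,0).
$$

*(iii) For $L$-Lipschitz $f$ and $g$,*
$$
S_sf(x)-S_sg(x)\le C+\max_{|y-x|\le C(1+s)}(f-g)(y).
$$

*Proof.* Put $\varsigma=1-e^{-\psi}\in(0,1)$. Then $\psi_r=c_L\varsigma$, $|D\psi|\le\varsigma$ and $0\le D^2\psi\le2\varsigma I$. This gives (i) for large $c_L$. Moreover $\psi>0$, $\psi(x,s)<1$ and $\psi\ge|y-x|-1-c_Ls$. Comparing $v-\psi$ with $w$ gives (ii). Then (iii) follows from (2.2). ∎

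**Lemma 2.3.** *If $v$ is a Lipschitz subsolution of (2.1), then $W(y):=\max_{0\le r\le s}\{v(y,r)+\nu r\}$ satisfies $F[W]\le\nu$ in $\{W>v(\cdot,0)\}$.*

*Proof.* Let $\chi$ touch $W$ from above at a point $y$ of this set, and let $r>0$ be a maximizer. Then $\chi(y')-\nu r'$ touches $v$ from above at $(y,r)$, relative to $\{r'\le s\}$. The subsolution inequality remains valid at a terminal time, so $F[\chi](y)\le\nu$. ∎

Our estimates will first be proved for the running minimum
$$
I_\mu[v](x,t):=\min_{0\le r\le t}\{v(x,r)+\mu r\}.
$$
For $R$-Lipschitz $g$ and convex $G$, define
$$
\Phi^G_t(z):=\max_{|p|\le R}\{p\cdot z-tG(p)\},\qquad J^G(x,t):=\mu t+\inf_y\{g(y)+\Phi_t^G(x-y)\}.
$$
The Hopf–Lax formula reads $u(x,t)=\inf_y\{g(y)+\Phi_t^{\bar H}(x-y)\}$. Since $t(\bar H\vee\mu)=\max_{0\le r\le t}\{r\bar H+(t-r)\mu\}$, the minimax theorem gives
$$
I_\mu[u]=J^{\bar H\vee\mu}. \tag{2.3}
$$

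## 3 The optimal measure and the estimate for a minimum of initial data

In this section the medium is fixed. The decomposition (3.1) below is the one used by Hu, Li, and Wen [12, Step 2 in the proof of Proposition 4.1].

**Proposition 3.1.** *Let Assumption 1 hold, and let $g_1,\dots,g_J$ be $L$-Lipschitz. Then*
$$
S_s\big(\min_jg_j\big)\ge\min_jS_sg_j-C\big(1+\sqrt{s\log J}\big).
$$

*Proof.* Put $g_0=\min_{j\ge1}g_j$ and $U_j(\cdot,t)=S_t\tilde g_j$. By (2.2), it suffices to bound $\min_{j\ge1}(U_j-U_0)(x,s)$ from above.

**Step 1: smooth, uniformly elliptic coefficients.** In this case the $U_j$ are classical solutions for $t>0$. On an auxiliary Wiener space with measure $\mathbb Q$, let $dX=\sigma(X)\,dW$ and $X(0)=x$. The processes $U_j(X(r),s-r)$ all solve one BSDE with a convex generator.

Define the bounded kernel and the measure
$$
q^*(r):=-\sigma^\top(\sigma\sigma^\top)^{-1}H_p\big(X(r),DU_0(X(r),s-r)\big),\qquad \frac{d\mathbb Q^*}{d\mathbb Q}:=\mathscr E\Big(\int_0^\cdot q^*\cdot dW\Big)_s,
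$$
where $\mathscr E$ is the stochastic exponential. Then $W^*=W-\int q^*dr$ is a $\mathbb Q^*$-Brownian motion.

Let $\hat Y_j$ and $\hat Z_j$ be $U_j-U_0$ and $\sigma^\top D(U_j-U_0)$, evaluated at $(X(r),s-r)$. Itô's formula gives
$$
d\hat Y_j=\big\{H(X,DU_j)-H(X,DU_0)-H_p(X,DU_0)\cdot(DU_j-DU_0)\big\}dr+\hat Z_j\cdot dW^*. \tag{3.1}
$$
The drift is nonnegative by convexity, and $|\hat Z_j|\le C$. Also $\min_{j\ge1}\hat Y_j(s)\le2L$. With $M_j=-\int_0^s\hat Z_j\cdot dW^*$, it follows that $\min_j\hat Y_j(0)\le2L+\max_jM_j$.

The measure $\mathbb Q^*$ does not depend on $j$. Hence, for $a>0$,
$$
\mathbb E^{\mathbb Q^*}\max_jM_j\le\frac1a\log\sum_j\mathbb E^{\mathbb Q^*}e^{aM_j}\le\frac{\log J}a+Cas.
$$
Optimizing in $a$ gives the claim, with $C$ independent of the ellipticity.

**Step 2: general coefficients.** Mollify $\sigma$ and $H$ at scale $\tau$, and append the columns of $\tau I$ to $\sigma$. Parts (i) and (ii) of Assumption 1 hold uniformly in $\tau\le1$, with a larger $\Lambda$. The corresponding solutions are equi-Lipschitz. By stability and uniqueness they converge to the $U_j$ as $\tau\to0$, and the estimate passes to the limit. ∎

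## 4 The estimates for the metric problem

We now estimate the fluctuations and the mean of maximal subsolutions. Sections 4–6 use the following sign condition, which implies $\bar H(0)\le0$.

**Assumption 2.** $H(y,0)\le0$ for all $y$.

Fix $\mu\in(0,1]$. Enlarging $R$ if necessary, assume that $\{\bar H\le1\}\subset B_R$, and put $K_0=K(R)+1$. Let $\lambda\ge0$ be a constant such that $p\mapsto H(y,p)-\lambda A(y)p\cdot p$ is always convex on $\bar B_{K_0}$. The choice $\lambda=0$ is always allowed. Set
$$
N:=\ell+\int_0^1\frac{d\beta}{\mu+\lambda\beta}\ \le\ \ell+\frac1\mu. \tag{4.1}
$$

Fix $\nu\ge\mu$. For open $O$, let $\mathcal S(O)$ be the set of $K_0$-Lipschitz functions on $\mathbb R^n$ with $F[w]\le\nu$ in $O$. For closed nonempty $\Gamma$ and open $V$, define
$$
m(x;\Gamma,V):=\sup\{w(x):w\in\mathcal S(V\setminus\Gamma),\ w\le0\text{ on }\Gamma\},\qquad m(x;\Gamma):=m(x;\Gamma,\mathbb R^n).
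$$
The supremum belongs to $\mathcal S(V\setminus\Gamma)$, and $0\le m\le K_0\operatorname{dist}(\cdot,\Gamma)$. By stability, it is an upper semicontinuous function of the coefficients in $V\setminus\Gamma$. It is therefore $\mathscr F(V\setminus\Gamma)$-measurable.

Maximality gives a comparison principle. For open $O\subset\mathbb R^n\setminus\Gamma$,
$$
w\in\mathcal S(O),\quad w\le m(\cdot;\Gamma)\text{ on }\partial O\quad\Longrightarrow\quad w\le m(\cdot;\Gamma)\text{ in }O. \tag{4.2}
$$
Indeed, the function equal to $m\vee w$ in $O$ and to $m$ elsewhere is a competitor. From (4.2) and the definition,
$$
0\le m(\cdot;\Gamma)-m(\cdot;\Gamma')\le K_0r\qquad\text{if }\Gamma\subset\Gamma'\subset\Gamma+\bar B_r. \tag{4.3}
$$
Finally, set $\zeta(y):=c\mu\langle y\rangle$, with $c$ so small that $\pm\zeta\in\mathcal S(\mathbb R^n)$.

### 4.1 The fluctuations

The next lemma is a form of the localization in sublevel sets used in [2, 3].

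**Lemma 4.1.** *Let Assumptions 1 and 2 hold. If $w\le k$ and $w\in\mathcal S(O\cap\{w<k\})$, then there is $v\in\mathcal S(O)$ with $w-CN\le v\le w$.*

*Proof.* Put $a=(\Lambda K_0)^{-2}$. On $(-\infty,k]$, let
$$
\beta'=-(1-\beta)(a\mu+\lambda\beta),\qquad \beta(k)=0,\qquad \varphi(s):=s-\int_{-\infty}^s(1-\beta).
$$
Then $0\le s-\varphi(s)\le\int_0^1(a\mu+\lambda\beta)^{-1}d\beta\le N/a$. Take $v=\varphi(w)$.

Where $w<k$, we have $\varphi'=\beta\in(0,1)$, so the following computation is valid for test functions. By the choice of $\lambda$ and Assumption 2,
$$
H(y,\beta p)\le\beta H(y,p)-\lambda\beta(1-\beta)Ap\cdot p.
$$
Therefore
$$
F[v]\le\beta\nu+\big(-\beta'-\lambda\beta(1-\beta)\big)ADw\cdot Dw\le\beta\nu+(1-\beta)\mu\le\nu.
$$

If $w(y)=k$, then $v(y')\ge v(y)-(\frac12a\mu K_0^2+o(1))|y'-y|^2$. A test function $\chi$ touching $v$ from above at $y$ thus has $D\chi=0$ and $D^2\chi\ge-a\mu K_0^2I$. Hence $F[\chi](y)\le\mu$. ∎

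As in [2, 4], we reveal the medium along growing sublevel sets. The additional observation is that the resulting martingale stays close to a process of bounded variation. No estimate on the speed of the level sets is then needed.

**Proposition 4.2.** *Let Assumptions 1 and 2 hold, and put $d=\operatorname{dist}(x,\Gamma)$. For $\theta\ge1$,*
$$
\mathbb P\big(|m(x;\Gamma)-\mathbb Em(x;\Gamma)|>C\sqrt{Nd\,\theta}\big)\le2e^{-\theta}.
$$

*Proof.* By (4.3) and stability, $m(\cdot;\Gamma\cap\bar B_j)$ decreases to $m(\cdot;\Gamma)$. So we may assume that $\Gamma$ is compact. Write $m=m(\cdot;\Gamma)$. Since $0\le m(x)\le K_0d$, we may also assume $d>4\sqrt nN$.

**Step 1: the exploration.** For $z\in\mathbb Z^n$ let $Q_z=z+(-1,1)^n$. Let $V_0$ be the union of the cubes $Q_z$ that meet $\Gamma$. Given $V_j$, set
$$
w_j:=m(\cdot;\Gamma,V_j),\qquad k_j:=\min_{\partial V_j}w_j,\qquad \kappa_j:=\max_{i\le j}k_i,\qquad \Gamma_j:=\bar V_j+\bar B_{2\sqrt n\,\ell}.
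$$
In a fixed ordering of $\mathbb Z^n$, take the first $z$ such that $z+[-\frac12,\frac12]^n$ contains a minimizer of $w_j$ on $\partial V_j$. Put $V_{j+1}=V_j\cup Q_z$.

Freeze all these sequences at the first index $J$ with $x\in\Gamma_J$. Since $x\notin\Gamma_0$ and $\bar V_{j+1}\subset\Gamma_j$, we have $x\notin V_j$ for all $j$.

**Step 2: the pathwise estimates.** Apply Lemma 4.1, with $O=\mathbb R^n\setminus\Gamma$, to the function equal to $w_i\wedge k_i$ in $V_i$ and to $k_i$ outside. This gives $m\ge k_i-CN$ off $V_i$. On the other hand, $m\le C$ on $V_0$, and the cube added at step $i$ contains a point where $m\le w_i=k_i$. Hence
$$
m\ge\kappa_j-CN\ \text{ off }V_j,\qquad m\le\kappa_j+CN\ \text{ on }\Gamma_j. \tag{4.4}
$$

We have $0\le\kappa_0\le C$. Evaluating (4.4) on $\partial V_{j+1}$ and at $x$ gives
$$
\kappa_{j+1}-\kappa_j\le CN,\qquad \kappa_j\le Cd.
$$
Since $m\ge\zeta-\max_\Gamma\zeta$, all added cubes lie in a deterministic bounded set. Each step adds a new cube, so $J$ is bounded.

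Let $m_j=m(\cdot;\Gamma_j)$. The second inequality in (4.4) and the definition of $m_j$ give $m\le\kappa_j+CN+m_j$. The first inequality and (4.2) give $m\ge\kappa_j-CN+m_j$ off $V_j$. Thus
$$
|m(x)-\kappa_j-m_j(x)|\le CN. \tag{4.5}
$$

**Step 3: the martingale.** Let $\mathscr G_j$ be generated by $(V_i,k_i)_{i\le j}$, and put $M_j=\mathbb E[m(x)\mid\mathscr G_j]$. If $B\in\mathscr G_j$ and $V$ is a finite union of cubes, then $B\cap\{V_j=V\}\in\mathscr F(V)$. The variable $m(x;\bar V+\bar B_{2\sqrt n\ell})$ is independent of $\mathscr F(V)$; denote its mean by $f(V)$. Then (4.5) yields
$$
|M_j-\kappa_j-f(V_j)|\le CN. \tag{4.6}
$$

By (4.3), $f(V_j)\in[0,K_0d]$ is nonincreasing, with steps at most $C$. So $D_j:=\kappa_j-f(V_j)$ is nondecreasing, has steps at most $CN$, and increases by at most $Cd$ in total. Its increments dominate the absolute increments of $\kappa_j+f(V_j)$.

Define stopping times by $\tau_0=0$ and
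$$
\tau_{i+1}=J\wedge\inf\{j>\tau_i:D_j\ge D_{\tau_i}+N\}.
$$
Then $\tau_I=J$ for a deterministic $I\le Cd/N$, and $|M_{\tau_{i+1}}-M_{\tau_i}|\le CN$ by (4.6).

Since $V_0$ is deterministic, $|M_0-\mathbb Em(x)|\le CN$. Since $m_J(x)=f(V_J)=0$, also $|M_J-m(x)|\le CN$. Azuma's inequality for $(M_{\tau_i})_{i\le I}$ finishes the proof. ∎

### 4.2 The mean for a half-space

For a unit vector $e$, let $m_r=m(\cdot;\{y\cdot e\le r\})$ and $h(r)=\mathbb Em_0(re)$. By stationarity, $\mathbb Em_r(y)=h(y\cdot e-r)$ when $y\cdot e\ge r$. Following [3], we show that $h$ is almost additive.

**Proposition 4.3.** *Let Assumptions 1 and 2 hold. There is $\alpha=\alpha(\nu,e)\in[0,K_0]$ such that*
$$
|h(r)-\alpha r|\le C\sqrt{Nr\log(2r/\mu)},\qquad r\ge1.
$$

*Proof.* Let $r,r'\ge1$ and $\tau=1/(r+r')$. Define
$$
\Delta:=\sup_{y\cdot e=r}\big(|m_0(y)-h(r)|-\tau\zeta(y)\big)^+.
$$
On this hyperplane $|m_0-h(r)|\le K_0r$, so only points with $|y|\le C(r+r')^2/\mu$ contribute. Proposition 4.2 and a union bound over a unit net give
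$$
\mathbb E\Delta\le C\sqrt{Nr\log((r+r')/\mu)}.
$$

Let $O=\{y\cdot e>r\}$. By convexity, $(1-\tau)w-\tau\zeta\in\mathcal S(O)$ whenever $w\in\mathcal S(O)$. Hence (4.2) gives, in $O$,
$$
(1-\tau)(m_0-h(r))-\tau\zeta-\Delta\le m_r,\qquad (1-\tau)m_r-\tau\zeta+h(r)-\Delta\le m_0.
$$
Taking expectations at $(r+r')e$, we obtain
$$
|h(r+r')-h(r)-h(r')|\le C\sqrt{Nr\log((r+r')/\mu)}. \tag{4.7}
$$

Sum (4.7) with $r'=r$ over dyadic scales. It follows that $\bar h(r)=\lim_k2^{-k}h(2^kr)$ exists and lies within the stated distance of $h(r)$. By (4.7), $\bar h$ is additive. Since $0\le\bar h(r)\le K_0r$, it is linear. ∎

## 5 The estimate for affine initial data

Here we use the half-space solutions as approximate correctors. Put $G=\bar H\vee\mu$.

**Proposition 5.1.** *Let Assumptions 1 and 2 hold. Let $\varepsilon\le1/3$, $\mu\in[\varepsilon,1]$ and $\theta\ge|\log\varepsilon|$, and set $E(s):=C\sqrt{N\theta(1+s)}$. With probability at least $1-e^{-\theta}$, for all $|x|\le\varepsilon^{-2}$, $0\le s\le\varepsilon^{-1}$ and $|p|\le R$,*
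$$
S_s\pi_p(x)\ge p\cdot x-sG(p)-E(s), \tag{5.1}
$$
$$
S_s\pi_p(x)\le p\cdot x-sG(p)+E(s)\qquad\text{if }\bar H(p)\ge\mu. \tag{5.2}
$$

*Proof.* **Step 1: one slope.** Fix $|p|\le R$ with $\nu:=\bar H(p)\ge\mu$. Put $e=p/|p|$, $\alpha=\alpha(\nu,e)$ and $p'=\alpha e$. For $s\ge1$, let $\rho=C_1s$ with $C_1$ large, and define
$$
w:=m_{-2\rho}-2\alpha\rho,\qquad D:=\max_{\bar B_\rho}|w-\pi_{p'}|.
$$
Propositions 4.2 and 4.3 and a union bound give, for $\theta'\ge1$,
$$
\mathbb P\Big(D>C\sqrt{Ns\,(\theta'+\log(2s/\mu))}\Big)\le e^{-\theta'}. \tag{5.3}
$$

The function $w-\nu r$ is a subsolution of (2.1) in $B_\rho$. By Lemma 2.2(ii),
$$
S_s\pi_{p'}(0)\ge-\nu s-2D-1. \tag{5.4}
$$
Divide by $s$ and let $s\to\infty$. By (5.3) and Lemma 2.1(ii), $\bar H(p')\le\nu$. Since $\bar H$ is convex and $\bar H(0)\le0<\nu$, this forces $\alpha\le|p|\le R$.

Take $\psi$ from Lemma 2.2, with $x=0$ and $L=K(R)$, and set
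$$
W(y):=\max_{0\le r\le s}\{S_r\pi_{p'}(y)-\psi(y,r)+\nu r\}.
$$
Because $|p'|\le R$, this function is $K_0$-Lipschitz. For large $C_1$ we have $W\le\pi_{p'}$ on $\partial B_\rho$.

Let $O=B_\rho\cap\{W>\pi_{p'}\}$. By Lemma 2.3, $W\in\mathcal S(O)$. On $\partial O$ we have $W\le\pi_{p'}\le w+D$. So (4.2) gives $W(0)\le2D$, and hence
$$
S_s\pi_{p'}(0)\le-\nu s+2D+1. \tag{5.5}
$$
Letting $s\to\infty$ now gives $\bar H(p')\ge\nu$. Therefore $p'=p$.

**Step 2: all slopes.** The law of $S_s\pi_p(x)-p\cdot x$ does not depend on $x$. This quantity is $C$-Lipschitz in $(x,s)$. By Lemma 2.2(iii), it changes by at most $C$ when $p$ moves by $\varepsilon$ and $s\le\varepsilon^{-1}$.

Apply (5.3)–(5.5), with $\theta'=C\theta$, at integer points $(x,s)$ and on an $\varepsilon$-net of $\bar B_R\cap\{\bar H\ge\mu\}$. There are at most $C\varepsilon^{-3n-1}$ such triples. This proves both estimates when $\bar H(p)\ge\mu$.

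If $\bar H(p)<\mu$, write $p=\tau\hat p$ with $\tau\in[0,1)$ and $\bar H(\hat p)=\mu$. By convexity and Assumption 2, $\tau S_s\pi_{\hat p}$ is a subsolution with datum $\pi_p$. So (5.1) for $p$ follows from (5.1) for $\hat p$. ∎

## 6 The estimate for Lipschitz initial data

This section extends Proposition 5.1 to general data. Write $\Phi_t=\Phi_t^G$ and $b=4n^{3/2}$. Given $(x,s)$, set
$$
a_p(y):=p\cdot(y-x)+sG(p).
$$
The next lemma plays the role of Alexander's convex hull approximation [1], but it involves no paths.

**Lemma 6.1.** *Let $s,M>0$, $t=bs$ and $x,y_0\in\mathbb R^n$. There are $p_0,\dots,p_{2n}\in\bar B_R$ such that, on $\mathbb R^n$,*
$$
a_{p_0}\ge\min\big\{\Phi_t(\cdot-y_0)-\Phi_{t+s}(x-y_0)-bM,\ a_{p_1}+M,\dots,a_{p_{2n}}+M\big\}. \tag{6.1}
$$

*Proof.* Put
$$
v=\frac{x-y_0}{t+s},\qquad c_0=\frac{\Phi_{t+s}(x-y_0)}{t+s},\qquad \beta(p)=c_0+G(p)-p\cdot v.
$$
The function $\beta$ is convex on $\bar B_R$, with minimum $0$ at some $\bar p$. With $z=y-x+sv$,
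$$
a_p(y)=p\cdot z+s\beta(p)-sc_0,\qquad \Phi_t(y-y_0)=tc_0+\max_{|p|\le R}\{p\cdot z-t\beta(p)\}.
$$

The set $\mathcal D=\{p\in\bar B_R:s\beta(p)\le M\}$ is compact and convex, with nonempty interior. By John's theorem [13], there are $p_0$ and a centered ellipsoid $\mathcal E$ with $p_0+\mathcal E\subset\mathcal D\subset p_0+n\mathcal E$. Let $e_1,\dots,e_n$ be the semi-axis vectors of $\mathcal E$. Let $p_1,\dots,p_{2n}$ be the points $p_0\pm e_i$.

Suppose that $a_{p_0}(y)<a_{p_i}(y)+M$ for all $i\ge1$. Then $|e_i\cdot z|\le2M$ for each $i$, and so
$$
(p-p')\cdot z\le bM\qquad\text{for all }p,p'\in\mathcal D.
$$
If $p\in\bar B_R\setminus\mathcal D$, then $\bar p+\frac M{s\beta(p)}(p-\bar p)\in\mathcal D$, which gives $(p-\bar p)\cdot z\le t\beta(p)$. Thus $(p-p_0)\cdot z-t\beta(p)\le bM$ for every $p\in\bar B_R$. Consequently
$$
\Phi_t(y-y_0)\le tc_0+p_0\cdot z+bM\le(t+s)c_0+a_{p_0}(y)+bM,
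$$
which is (6.1). ∎

**Proposition 6.2.** *Under the hypotheses of Proposition 5.1, with probability at least $1-e^{-\theta}$, for every $R$-Lipschitz $g$,*
$$
|I_\mu[u^\varepsilon]-I_\mu[u]|\le C\sqrt{N\theta\varepsilon}\qquad\text{on }B_1\times[0,1].
$$

*Proof.* The left side is at most $C$, so we may take $\varepsilon$ small. We work on the event of Proposition 5.1. By scaling and (2.3), it suffices to prove
$$
\Big|\min_{0\le r\le t}\{S_rg(x)+\mu r\}-J^G(x,t)\Big|\le CE(t)\qquad\text{for }|x|,t\le\varepsilon^{-1}. \tag{6.2}
$$

**Step 1: the lower bound.** Take $s=t$ in the definition of $a_p$. By the definition of $J^G$,
$$
g\ge J^G(x,t)-\mu t+\min_{|p|\le R}a_p.
$$
On $B_{C(1+t)}(x)$, restricting the minimum to a net of $C(1+t)^n$ slopes changes it by at most $C$. By (5.1), $S_ta_p(x)\ge-E(t)$. Lemma 2.2(iii) and Proposition 3.1 therefore give
$$
S_tg(x)+\mu t\ge J^G(x,t)-CE(t).
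$$
By (2.3), $J^G$ is nonincreasing in time. Applying the last bound at each $r\le t$ proves one half of (6.2).

**Step 2: one time step.** Let $s\le\varepsilon^{-1}$, $|x|\le\varepsilon^{-2}$ and $f=\Phi_{bs}(\cdot-y_0)$. We claim that
$$
\min\{S_sf(x),\ f(x)-\mu s\}\le\Phi_{(b+1)s}(x-y_0)+CE(s). \tag{6.3}
$$
Let $\omega=C(1+\sqrt s)$ be the error in Proposition 3.1 for $2n+1$ functions. Apply Lemma 6.1 with $M=2E(s)+\omega+1$.

Let $\mathcal T=S_s$ if $\bar H(p_0)\ge\mu$, and let $\mathcal Tw=w-\mu s$ otherwise. In both cases $\mathcal Ta_{p_0}(x)\le E(s)$ and $\mathcal Ta_{p_i}(x)\ge-E(s)$. Applying $\mathcal T$ to (6.1) gives
$$
E(s)+\omega\ge\min\{\mathcal Tf(x)-\Phi_{(b+1)s}(x-y_0)-bM,\ M-E(s)\}.
$$
The second entry exceeds the left side, so (6.3) follows.

**Step 3: the upper bound.** The case $t\le1$ follows from (2.2). For $t>1$, choose $t_0\in[1,2)$ and $\bar k\le C\theta$ such that the sequence
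$$
s_k=t_k/b,\qquad t_{k+1}=t_k+s_k
$$
satisfies $t_{\bar k}=t$. Define sets of times by $\Sigma_0=\{0\}$ and $\Sigma_{k+1}=\Sigma_k\cup(\Sigma_k+s_k)$. Fix $y_0$ and put
$$
W_k:=\min_{r\in\Sigma_k}\{S_r\tilde g-\mu(t_k-r)\},\qquad f_k:=g(y_0)+\Phi_{t_k}(\cdot-y_0).
$$
Since $\Phi_{t_0}\ge R|\cdot|-C$, we have $W_0\le f_0+C$ everywhere.

The function $W_k$ is a minimum of at most $2^k$ functions, each $K(R)$-Lipschitz. Proposition 3.1 thus gives
$$
W_{k+1}\le\min\{S_{s_k}W_k,\ W_k-\mu s_k\}+CE(s_k).
$$
Suppose that $W_k\le f_k+d_k$ on a ball $B_\rho(x)\subset B_{\varepsilon^{-2}}$. By Lemma 2.2(iii) and (6.3),
$$
W_{k+1}\le f_{k+1}+d_k+CE(s_k)\qquad\text{on }B_{\rho-C(1+s_k)}(x).
$$

The $s_k$ grow geometrically from $s_0\ge1/b$. Hence $\sum_k(1+s_k)\le Ct$ and $\sum_kE(s_k)\le CE(t)$. Starting from a radius $Ct$, we obtain $W_{\bar k}(x)\le f_{\bar k}(x)+CE(t)$. Since $\Sigma_{\bar k}\subset[0,t]$, taking the infimum over $y_0$ proves the other half of (6.2). ∎

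## 7 The removal of the sign condition

In this section Assumption 2 is replaced by the normalization $\bar H(0)=0$. We restore the sign condition by subtracting a smooth random function from the solution. The first lemma is a version of Krylov's method of shaking the coefficients [16].

**Lemma 7.1.** *For $L,\eta>0$ there is a deterministic map $\mathcal M$ from $L$-Lipschitz functions to smooth $L$-Lipschitz functions with the following properties. It commutes with translations and does not increase the supremum norm. The second and third derivatives of $\mathcal Mw$ are bounded by a constant $C(L,\eta)$. If $F[w]\le\nu$ in $B_1(x)$, then $F[\mathcal Mw](x)\le\nu+\eta$.*

*Proof.* For small $\tau$, set $w^\tau(y)=\max_{y'}\{w(y')-|y-y'|^2/(2\tau)\}$ and $\mathcal Mw=w^\tau*\varrho_\tau$. Only the last property needs proof.

Let $\chi$ touch $w^\tau$ from above at $y\in B_{2\tau}(x)$. Let $y'$ be a maximizer, so that $|y'-y|\le2L\tau$. The theorem on sums [8, Theorem 3.2] gives a matrix $X$ such that $(D\chi(y),X)$ lies in the closed superjet of $w$ at $y'$ and
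$$
\operatorname{tr}(A(y')X)-\operatorname{tr}(A(x)D^2\chi(y))\le\frac3{2\tau}|\sigma(y')-\sigma(x)|^2\le C\tau.
$$
Hence $-\operatorname{tr}(A(x)D^2w^\tau)+H(x,Dw^\tau)\le\nu+C\tau$ in $B_{2\tau}(x)$, with the coefficients frozen at $x$.

Since $w^\tau$ is semiconvex, this inequality holds almost everywhere, and the singular part of $D^2w^\tau$ is nonnegative. Convolution and Jensen's inequality give the result. ∎

Let $K_1=K(1)$, which bounds the Lipschitz constant of $S_t0$.

**Lemma 7.2.** *Let Assumption 1 hold, let $\bar H(0)=0$, and let $\eta\in(0,1)$. There are sequences $T_k\ge\ell$ and $\delta_k\to0$ with the following properties. The numbers $\theta_k:=(T_k/T_0)^{1/4}$ satisfy $2\theta_k\le\theta_{k+1}\le C_\eta\theta_k^{5/4}$. With probability at least $1-e^{-\theta_k}$, there is $w\in C^2(\mathbb R^n)$ such that*
$$
|w|\le\delta_kT_k,\qquad |Dw|\le K_1+2,\qquad F[w]\le2\eta\ \text{ in }B_{T_k}. \tag{7.1}
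$$

*Proof.* For a small $\delta$ and a large $T_0\ge\ell\vee\delta^{-1}$, set
$$
\delta_k=2^{-k}\delta,\qquad T_{k+1}=\delta_k^{-4}T_k,\qquad \eta_k=(2-2^{-k})\eta.
$$
Then $\theta_{k+1}=\theta_k/\delta_k$, which gives the stated growth.

Call $z$ *$k$-good* if some $w\in C^2(\mathbb R^n)$ satisfies $|w|\le\delta_kT_k$ and $|Dw|\le K_1+\eta_k$ everywhere, and $F[w]<\eta_k$ on $\bar B_{T_k}(z)$. This is an open condition on the coefficients in that ball. Let $P_k$ be the probability that $0$ is not $k$-good.

**Step 1: the first scale.** Put
$$
W_T=\max_{0\le r\le T}\{S_r0+\eta r/2\}-\eta T/2.
$$
By Lemma 2.1(ii), almost surely $\max_{\bar B_{2T}}|W_T|=o(T)$. For large $T$, Lemma 2.3 then gives $F[W_T]\le\eta/2$ in $B_{2T}$. Truncating at $\pm\delta T$ and applying Lemma 7.1, we see that $P_0\to0$ as $T_0\to\infty$.

Smoothing a subsequential limit of $W_T-W_T(0)$ also gives, almost surely, a smooth function $\Psi$ with $|D\Psi|\le K_1$ and $F[\Psi]\le\eta$ in all of $\mathbb R^n$.

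**Step 2: the next scale.** Suppose that at most $\delta_k^{-2}$ points of the lattice $(T_k/n)\mathbb Z^n$ in $B_{2T_{k+1}}$ fail to be $k$-good. We show that $0$ is $(k+1)$-good.

Take a smooth partition of unity $(\chi_z)$ subordinate to the balls $B_{T_k}(z)$ around lattice points, with $|D^i\chi_z|\le CT_k^{-i}$. For good $z$, let $v_z$ be a function as in the definition. Otherwise let $v_z=0$. By convexity, $v=\sum_z\chi_zv_z$ satisfies
$$
|Dv|\le K_1+\eta_k+C\delta_k,\qquad F[v]\le\sum_z\chi_zF[v_z]+C(\delta_k+T_k^{-1}). \tag{7.2}
$$

On each of the at most $\delta_k^{-2}$ bad balls, the values of $\Psi-v$ lie in an interval of length $CT_k$. Choose a smooth $\varphi$ such that $\varphi'=1$ on these intervals and
$$
0\le\varphi'\le1,\qquad |\varphi''|\le C/T_k,\qquad |\varphi|\le C\delta_k^{-2}T_k.
$$
Put $w=v+\varphi(\Psi-v)$. Then $Dw$ is a convex combination of $Dv$ and $D\Psi$, and
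$$
F[w]\le(1-\varphi')F[v]+\varphi'F[\Psi]+C/T_k.
$$
On the bad balls $\varphi'=1$. Since $T_k^{-1}\le\delta_k$, it follows that $F[w]\le\eta_k+C\delta_k$ on $\bar B_{T_{k+1}}$. Also $|w|\le C\delta_k^2T_{k+1}$. If $\delta$ is small in terms of $\eta$, then $0$ is $(k+1)$-good.

**Step 3: the probabilities.** If $0$ is not $(k+1)$-good, more than $\delta_k^{-2}$ of the $C\delta_k^{-4n}$ lattice points are bad. At least $c\delta_k^{-2}$ of them are at mutual distance $3T_k$ or more, and the corresponding events are independent.

Fix $a\ge1$ such that $C\delta_k^{-4n}\le e^{a\theta_k/2}$ for all $k$. If $P_k\le e^{-a\theta_k}$ and $\delta\le c/2$, then
$$
P_{k+1}\le(C\delta_k^{-4n}P_k)^{c\delta_k^{-2}}\le e^{-a\theta_{k+1}}.
$$
Neither $a$ nor $\theta_k$ depends on $T_0$. By Step 1, we may choose $T_0$ with $P_0\le e^{-a}$, and induction completes the proof. ∎

**Proposition 7.3.** *Let Assumption 1 hold, let $\bar H(0)=0$, and let $\mu\in(0,1]$. There is $C$, depending also on $\mu$ and $\mathbb P$, such that the following holds for $\varepsilon\le1/3$ and $\theta\ge|\log\varepsilon|$. With probability at least $1-e^{-\theta}$, for every $R$-Lipschitz $g$,*
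$$
|I_\mu[u^\varepsilon]-I_\mu[u]|\le C\theta^3\sqrt\varepsilon\qquad\text{on }B_1\times[0,1].
$$

*Proof.* Put $\eta=\mu/5$. We may take $\varepsilon$ small, and only large $k$ will be used.

**Step 1: a modified medium.** For $z\in\mathbb R^n$, let $w_z$ be the supremum of all Lipschitz functions satisfying (7.1) with $B_{T_k}(z)$ in place of $B_{T_k}$. If there is none, call $z$ exceptional and set $w_z=0$. By stability, $w_z(y)$ is jointly measurable in $z$, $y$ and the coefficients. With $\mathcal M$ from Lemma 7.1, define
$$
\phi_k(y):=\int\varrho_{T_k/2}(y-z)\,(\mathcal Mw_z)(y)\,dz.
$$
This field is stationary, and its value at $y$ depends only on the medium in $B_{2T_k}(y)$. It satisfies $|\phi_k|\le T_k$, and its derivatives of orders one to three are bounded uniformly in $k$.

As in (7.2),
$$
F[\phi_k](y)\le3\eta+C(\delta_k+T_k^{-1})+CT_k^{-n}\,\big|\{z\in B_{T_k}(y):z\text{ is exceptional}\}\big|.
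$$
For $\rho\ge T_k$, apply Markov's inequality to the measure of the exceptional set in $B_{2\rho}$. For large $k$ this gives
$$
\mathbb P\big(F[\phi_k]\le4\eta\text{ in }B_\rho\big)\ge1-C\rho^ne^{-\theta_k}. \tag{7.3}
$$

Now set
$$
H_k(y,p):=H(y,p+D\phi_k)-\operatorname{tr}(AD^2\phi_k)-\max\{F[\phi_k],4\eta\}.
$$
The pair $(\sigma,H_k)$ satisfies Assumptions 1 and 2, with range $5T_k$ and with $\Lambda$ independent of $k$. Let $u_k^\varepsilon$ be its solution of (1.1), and let $\bar H_k$ be its effective Hamiltonian. Put $G_k=(\bar H_k+4\eta)\vee\mu$.

**Step 2: comparison with the original medium.** If $U$ solves (2.1), then $U-\phi_k+4\eta t$ solves the equation for $H_k$ wherever $F[\phi_k]\le4\eta$. Suppose that $\varepsilon T_k\le1$. On the event (7.3) with $\rho=C/\varepsilon$, Lemma 2.2(ii) and (2.2) give
$$
|u_k^\varepsilon-u^\varepsilon-4\eta t|\le C\varepsilon T_k\qquad\text{on }B_1\times[0,1].
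$$
Apply Proposition 6.2 to $H_k$ at level $\eta$, where $N\le CT_k$. We obtain, for all $R$-Lipschitz $g$ simultaneously,
$$
|I_\mu[u^\varepsilon]-J^{G_k}|\le C\sqrt{T_k\theta\varepsilon}\qquad\text{on }B_1\times[0,1], \tag{7.4}
$$
with probability at least $1-e^{-\theta}-C\varepsilon^{-n}e^{-\theta_k}$.

**Step 3: the effective Hamiltonians.** For $g=\pi_p$ we have $J^{G_k}(0,1)=\mu-G_k(p)$. Use (7.4) for $k$ and $k+1$, with $\theta=\theta_k$ and $\varepsilon=\varepsilon_k:=e^{-\theta_k/(2n)}$. Both events have probability tending to one. For large $k$ they intersect, so
$$
\max_{\bar B_R}|G_{k+1}-G_k|\le C\sqrt{T_{k+1}\theta_k\varepsilon_k}\le\varepsilon_k^{1/3}.
$$
The same application of (7.4), combined with Lemma 2.1(ii), shows that $G_k\to\bar H\vee\mu$ pointwise. Hence
$$
\max_{\bar B_R}|G_k-\bar H\vee\mu|\le2\varepsilon_k^{1/3}.
$$

**Step 4: the choice of $k$.** Given $\varepsilon$ and $\theta$, take the least $k$ with $\theta_k\ge6n\theta$. Then $T_k\le C\theta^5$ and $\varepsilon_k^{1/3}\le\varepsilon$. If $\varepsilon T_k>1$, the claimed bound is trivial. Otherwise it follows from (2.3), Step 3, and (7.4) with $2\theta$ in place of $\theta$. ∎

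## 8 Optimal rate of convergence

We can now answer Problem (R). For $\mu>0$, let
$$
\mathcal R_\mu:=\big\{(x,t)\in B_1\times[0,1]:\ u(x,r)-u(x,t)\ge(\min\bar H+2\mu)(t-r)\ \text{ for all }r\in[0,t]\big\}.
$$
The function $r\mapsto u(x,r)+r\min\bar H$ is nonincreasing. Therefore every point of $B_1\times(0,1]$ at which $u$ is differentiable and $\bar H(Du)>\min\bar H$ lies in some $\mathcal R_\mu$.

**Theorem 8.1.** *Suppose that Assumption 1 holds, and let $R\ge1$ and $\mu\in(0,1]$. There is $C=C(\mathbb P,R,\mu)$ such that the following holds for all $\varepsilon\in(0,1/3]$ and $\theta\ge|\log\varepsilon|$. With probability at least $1-e^{-\theta}$, for every $R$-Lipschitz $g$,*
$$
|u^\varepsilon-u|\le C\theta^3\sqrt\varepsilon\qquad\text{on }\mathcal R_\mu.
$$

*Proof.* Let $p_*$ minimize $\bar H$. Replace $H$ by $H(y,p+p_*)-\min\bar H$, and add $t\min\bar H-p_*\cdot x$ to both solutions. This changes only $\Lambda$ and $R$, so we may assume $\bar H(0)=\min\bar H=0$.

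We work on the event of Proposition 7.3 and call its bound $\delta$. Let $(x,t)\in\mathcal R_\mu$. For $r\le t$,
$$
I_\mu[u](x,r)\ge u(x,t)+\mu t+\mu(t-r),
$$
with equality at $r=t$. In particular, $u^\varepsilon(x,t)\ge I_\mu[u^\varepsilon](x,t)-\mu t\ge u(x,t)-\delta$.

For the upper bound, let $r$ attain the minimum in $I_\mu[u^\varepsilon](x,t)$. The estimates at times $r$ and $t$ give
$$
u(x,t)+\mu t+\mu(t-r)-\delta\le u^\varepsilon(x,r)+\mu r\le u(x,t)+\mu t+\delta.
$$
Hence $t-r\le2\delta/\mu$. By (2.2),
$$
u^\varepsilon(x,t)\le u^\varepsilon(x,r)+C(t-r)+C\varepsilon\le u(x,t)+C\delta/\mu.\qquad∎
$$

Under the sign condition, the constants no longer depend on the law, and the flat spot can be included.

**Corollary 8.2.** *Suppose that Assumptions 1 and 2 hold and that $\min\bar H=0$. Let $\varepsilon\le1/3$, $\mu\in[\varepsilon,1]$ and $\theta\ge|\log\varepsilon|$, and let $N$ be given by (4.1). There is $C=C(n,\gamma,\Lambda,R)$ such that, with probability at least $1-e^{-\theta}$, for every $R$-Lipschitz $g$,*
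$$
|u^\varepsilon-u|\le C\mu^{-1}\sqrt{N\theta\varepsilon}\qquad\text{on }\mathcal R_\mu,
$$
$$
\Big|\min_{0\le r\le t}u^\varepsilon(x,r)-u(x,t)\Big|\le\mu+C\sqrt{N\theta\varepsilon}\qquad\text{on }B_1\times[0,1]. \tag{8.1}
$$

*Proof.* For the first bound, repeat the last proof with Proposition 6.2 in place of Proposition 7.3. For the second, combine Proposition 6.2 with $I_0[u]=u$ and $0\le I_\mu[v]-I_0[v]\le\mu$. ∎

In particular, (8.1) bounds $u-u^\varepsilon$ from above everywhere. Up to a constant, the bound is:

- $\sqrt{\theta\varepsilon}$ if $\sigma=0$, by taking $\mu=\varepsilon$ and $\lambda$ large;
- $\sqrt{\theta\varepsilon|\log\varepsilon|}$ if $H$ is uniformly convex on bounded sets of $p$, by taking $\mu=\varepsilon$ and some $\lambda>0$;
- $(\theta\varepsilon)^{1/3}$ in general, by taking $\mu=(\theta\varepsilon)^{1/3}\wedge1$.

**Remark 8.3.** The exponent $1/2$ in Theorem 8.1 is optimal in every dimension, by an example of the type given in [19]. Take
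$$
A=I,\qquad H(p)=|p|+\big((|p|-3)^+\big)^2,\qquad g(x)=2x_1+|x_1|.
$$
The slopes stay in $[1,3]e_1$, where $H$ is linear. Thus $u(x,t)=g(x-te_1)$, and $u^\varepsilon$ is its Gaussian average with variance $2\varepsilon t$. Every point of $B_1\times[0,1]$ lies in $\mathcal R_{1/2}$, and $u^\varepsilon-u=2\sqrt{\varepsilon t/\pi}$ on $\{x_1=t\}$.

For $n=1$, randomness alone produces an error of this order. Let $\sigma=0$, $g(x)=x$ and $H=(p-\xi(y))^2$. Here $\xi$ is stationary, centered, bounded, Lipschitz and of finite range, with $\int\mathbb E[\xi(0)\xi(y)]\,dy>0$. The Hopf–Lax formula for $u^\varepsilon-\varepsilon\int_0^{x/\varepsilon}\xi$ gives
$$
(u^\varepsilon-u)(0,1)\le\varepsilon\int_{-2/\varepsilon}^0\xi(y)\,dy.
$$
By the central limit theorem, the right side is below $-\sqrt\varepsilon$ with probability bounded away from zero as $\varepsilon\to0$.

**Remark 8.4.** Three finer questions are not settled here. We do not claim that the power $\theta^3$ is sharp. We do not know whether the one-sided exponent $1/3$ on the flat spot is sharp. For first-order or uniformly convex equations with $n\ge2$, the analogy with first-passage percolation suggests an exponent above $1/2$, which our concentration estimate cannot reach.
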